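\documentclass[12pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref,enumerate}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{obs}{Observation}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ps}{p_\star}

\title{Cutoff for inhomogeneous zero-range processes\\ on arbitrary networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First observed in card shuffling, the cutoff phenomenon is expected to be widespread among conservative particle systems. For zero-range processes, however, the lack of duality has confined the known proofs to the complete graph and to one-dimensional geometries. We show that a Poincar\'e inequality valid far from equilibrium can take the place of duality. Our main result is that zero-range processes with site-dependent, uniformly increasing, asymptotically affine rates exhibit cutoff at positive density on \emph{every} sequence of reversible networks. With $m$ particles, mixing takes a time of order $\tau\log m$ and occurs within a window $O(\tau\log\log m)$, where $\tau$ is the relaxation time of one particle. On graphs with subpolynomial relaxation time, such as regular expanders and hypercubes, cutoff at fixed density holds for all rates whose increments are bounded away from $0$ and $\infty$.
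\end{abstract}
\tableofcontents

\newpage
\section{Introduction}
\subsection{Entropy decay and cutoff}

Let $S_t=e^{tQ}$ be an irreducible Markov semi-group on a finite set $\Omega$, reversible with respect to a law $\pi$. For a law $\mu$ with density $f=\mu/\pi$, write $\ent(\mu):=\pi(f\log f)$. Starting from $x\in\Omega$, the approach to equilibrium is recorded by the non-increasing functions
\begin{eqnarray*}
d(x,t)\ :=\ \max_{A\subseteq\Omega}\left|S_t(x,A)-\pi(A)\right|, & \quad & H(x,t)\ :=\ \ent\left(S_t(x,\cdot)\right).
\end{eqnarray*}
The \emph{mixing times} are $\tmix(x,\varepsilon):=\min\{t\ge0\colon d(x,t)\le\varepsilon\}$ and $\tmix(\varepsilon):=\max_x\tmix(x,\varepsilon)$. A sequence of chains exhibits \emph{cutoff} \cite{Diaconis} if, for every $\varepsilon\in(0,\frac12)$,
\begin{eqnarray}
\label{cutoff}
\frac{\tmix(1-\varepsilon)}{\tmix(\varepsilon)} & \longrightarrow & 1.
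\end{eqnarray}

Writing $\cE(f,g):=-\pi(fQg)$, the \emph{modified log-Sobolev inequality} (\textsc{MLSI}) with constant $\alpha$ asserts that $\cE(f,\log f)\ge\alpha\,\pi(f\log f)$ for all densities $f$. It forces the entropy to decay at rate $\alpha$, and often gives the mixing time up to a constant factor. It cannot decide whether (\ref{cutoff}) holds. For that, one must rule out that the chain is already mixed on one event of substantial probability while still far from equilibrium on another. This is a question about the fluctuations of the non-equilibrium law $S_t(x,\cdot)$, and we address it here for zero-range processes.

\subsection{Zero-range dynamics on a network}

Spitzer's \emph{zero-range process} (\textsc{ZRP}) \cite{Spitzer} is specified by:
\begin{itemize}
\item a number $n\ge2$ of sites and a number $m$ of particles;
\item an irreducible stochastic matrix $P$ on $[n]:=\{1,\ldots,n\}$, reversible with respect to a probability vector $p$, which we call the \emph{network};
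\item rate functions $r_1,\ldots,r_n\colon\Z_+\to\R_+$, vanishing only at $0$.
\end{itemize}
Its state space is $\Omega_m:=\{x\in\Z_+^n\colon x_1+\cdots+x_n=m\}$. With $(e_1,\ldots,e_n)$ the canonical basis, its generator and reversible law are
\begin{eqnarray}
(Qf)(x) & := & \sum_{i,j}r_i(x_i)P_{ij}\left(f(x+e_j-e_i)-f(x)\right),\\
\label{statio}
\pi(x)\ =\ \pi_m(x) & \propto & \prod_{i=1}^n\frac{p_i^{x_i}}{r_i(1)\cdots r_i(x_i)}.
\end{eqnarray}
Loops are allowed, so every connected weighted graph is covered up to a change of time unit. We write $\ps:=\min_ip_i$, and $\tau$ for the inverse of the spectral gap of $P$. The rate increments and the rates per particle are
\begin{eqnarray*}
a_i(k)\ :=\ r_i(k+1)-r_i(k), & \quad & \sigma_i(k)\ :=\ \frac{r_i(k)}{k}.
\end{eqnarray*}

\begin{assumption}\label{assume:rates}
All increments $a_i(k)$, for $i\in[n]$ and $k\ge0$, belong to $[\delta,\Delta]\subseteq(0,\infty)$.
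\end{assumption}

Functional inequalities under hypotheses of this kind have a long history, see \cite{LSV,DP,BCDP,CP,CDP,HSgap}. In particular, a conjecture of Caputo, Dai Pra \& Posta was confirmed by the following result.

\begin{theorem}[Hermon \& Salez, \cite{HS}]\label{th:HS}
Under Assumption \ref{assume:rates}, the mean-field \textsc{ZRP}, defined by $P_{ij}=p_j$, satisfies a \textsc{MLSI} with constant $\delta^2/(2\Delta)$.
\end{theorem}

\subsection{Results and related works}

Much less is known about cutoff. On the complete graph, it was proved for constant rates by Merle \& Salez \cite{MS}, for bounded monotone rates by Hermon \& Salez \cite{HSbd}, and for a class of unbounded rates by Tran \cite{Tran}. On the cycle, the constant-rate case is linked by a bijection to Lacoin's work on exclusion \cite{Lacoin}, and there are results for asymmetric dynamics on a segment \cite{Rameh}. We know of no result for non-linear rates in any other geometry. The obstacle is that the mean occupation numbers do not solve a closed equation. Even for the exclusion process, where they do, cutoff on higher-dimensional tori was obtained only this year, by Chen \cite{Chen} and by Hermon, Kozma \& Salez \cite{HKS}. The latter work covers a large class of graphs, under a heat-kernel condition which excludes expanders and the hypercube.

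Our estimates hold on all networks. The rates enter through the quantity
\begin{eqnarray}
\Lambda & := & \max_{i\in[n]}\ \max_{1\le k\le m}\ k\left(a_i(k)-\sigma_i(k)\right)^2.
\end{eqnarray}
Call the rates \emph{asymptotically affine} if $|a_i(k)-c_i|\le B/\sqrt{k+1}$ for some slopes $c_1,\ldots,c_n$ and a fixed constant $B$. In that case, $\Lambda\le9B^2$. Examples are $k+{\bf 1}_{(k\ge1)}$, $k+\sqrt k$, and all site-dependent rates satisfying Assumption \ref{assume:rates} that are affine beyond a fixed height. The interaction need not be weak. For $m\ge3$, set
\begin{eqnarray}
\kappa & := & \left(1+\frac1{m\ps}\right)\left(1+\min\{\Lambda,\tau\}\right)\log m.
\end{eqnarray}
Our first result says that the entropy collapses soon after the total-variation distance has left the vicinity of $1$.

\begin{theorem}[Entropy collapse and mixing window]\label{th:window}
Under Assumption \ref{assume:rates}, for each $\varepsilon\in(0,\frac12)$ there is $C=C(\delta,\Delta,\varepsilon)$ such that, on every network and from every $x\in\Omega_m$,
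\begin{eqnarray}
\label{collapse}
H\left(x,\tmix(x,1-\varepsilon)+C\tau\log\kappa\right) & \le & C,\\
\label{window}
\tmix(x,\varepsilon)-\tmix(x,1-\varepsilon) & \le & C\tau\log\kappa.
\end{eqnarray}
\end{theorem}

We complement this with the order of magnitude of the mixing time.

\begin{theorem}[Universality of cutoff]\label{th:cutoff}
Consider any sequence of \textsc{ZRP}'s satisfying Assumption \ref{assume:rates} with fixed $\delta,\Delta$, such that $m\to\infty$ and $\ps\ge m^{-1-o(1)}$. Suppose that either
\begin{enumerate}[(a)]
\item $\Lambda\le m^{o(1)}$, or
\item $\tau\le m^{o(1)}$ and $\max_ip_i\le m^{-3/4}$.
\end{enumerate}
Then cutoff occurs, and $\tmix(\varepsilon)$ is of order $\tau\log m$ for every $\varepsilon\in(0,1)$.
\end{theorem}

The condition on $\ps$ holds for every symmetric matrix $P$ when $m\ge cn$, and for simple random walk on every connected graph $(V,E)$ when $m\ge c|E|$. In both cases, asymptotically affine rates yield cutoff with a window $O(\tau\log\log m)$, with no further condition on the geometry. Part (b) dispenses with asymptotic affinity: when $m\asymp n$, Assumption \ref{assume:rates} alone implies cutoff on regular expanders, hypercubes, and all regular graphs with $\tau=n^{o(1)}$. Some lower bound on $\ps$ is needed even for independent particles, in view of Lacoin's example \cite{LacoinProd}. We do not identify the location of the cutoff, and Theorem \ref{th:window} gives no useful information when $\Lambda$ and $\tau$ are both polynomial in $m$.

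The general plan follows the varentropy method of Salez \cite{Salez}; see also Pedrotti \& Salez \cite{PS} for the link between cutoff and non-equilibrium Poincar\'e inequalities. In the applications given there, such inequalities come from curvature bounds, which we do not have. Instead, we use the tagged particle on which the proof of Theorem \ref{th:HS} rests. It produces an energy which decays along the semi-group, but this energy ignores where the particles are, whereas the noise is generated exactly where they are. The following remark connects the two.

\begin{obs}[Relabelling]\label{obs}
Put a tagged particle at an occupied site $i$ of a configuration $x$. Moving the tagged particle to $j$ and moving an ordinary particle from $i$ to $j$ lead to the same aggregated configuration, namely $x+e_j$.
\end{obs}

As a consequence, the effect of an ordinary jump equals that of a tagged jump, up to a second-order difference. These differences turn out to be dissipated by the energy, with the true jump rates as weights. This leads to Proposition \ref{pr:poincare}, our main tool, which remains effective when all particles start on one site.

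\section{Proofs}

Assumption \ref{assume:rates} is in force throughout. The letter $C$ denotes constants depending only on $\delta,\Delta,\varepsilon$, and $A\lesssim B$ means $A\le C\kappa^CB$. We set $\ell:=\log(m/\ps)$, and note that
\begin{eqnarray*}
n\ \le\ 1/\ps\ \lesssim\ m, \qquad \ell\ \le\ C\kappa, \qquad \tau\ \ge\ 1/2.
\end{eqnarray*}

\subsection{Tagged particle and energy decay}

Equip $\R^n$ with $\langle\varphi,\psi\rangle:=\sum_ip_i\varphi_i\psi_i$ and the associated norm $\|\cdot\|$. Write $\langle\varphi\rangle:=\langle\varphi,1\rangle$ and $\osc(\varphi):=\max\varphi-\min\varphi$. Products and inequalities between vectors are coordinate-wise. Let $L:=P-I$, $\cD(\varphi,\psi):=-\langle L\varphi,\psi\rangle$ and $\cD(\varphi):=\cD(\varphi,\varphi)$. By the definition of $\tau$,
\begin{eqnarray}
\label{gap}
\frac{\ps}{2}\,\osc(\varphi)^2\ \le\ \|\varphi-\langle\varphi\rangle\|^2\ \le\ \tau\cD(\varphi)\ \le\ \tau^2\|L\varphi\|^2.
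\end{eqnarray}
The Green kernel $G(i,j):=\int_0^\infty\left(e^{sL}(i,j)/p_j-1\right)ds$ is symmetric. Its integrand is at least $-1$, and at most $e^{-s/\tau}/\ps$ in absolute value. We thus have
\begin{eqnarray}
\label{green}
LG(i,\cdot)=1-\frac{e_i}{p_i},\qquad 0\le G(i,i)\le\frac{\tau}{\ps},\qquad G(i,j)\ge-\tau\left(1+\log\frac1\ps\right).
\end{eqnarray}
Next, (\ref{statio}) shows that for $z\in\Omega_{m-1}$ and $i\in[n]$,
\begin{eqnarray}
\label{palm}
r_i(z_i+1)\,\pi_m(z+e_i) & = & \zeta_m\,p_i\,\pi_{m-1}(z),
\end{eqnarray}
where $\zeta_m=\sum_x\pi_m(x)\sum_ir_i(x_i)\le\Delta m$. For an observable $F$, define the vector
\begin{eqnarray*}
\widehat F(z) & := & \left(F(z+e_1),\ldots,F(z+e_n)\right),
\end{eqnarray*}
and let $\lip(F):=\max_z\osc(\widehat F(z))$. This is the Lipschitz constant for $\dist(x,y):=\frac12\sum_i|x_i-y_i|$. As noted in \cite{HSgap}, the identity (\ref{palm}) implies that on $\Omega_m$,
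\begin{eqnarray}
\label{dirichlet}
\cE(F,F) & = & \zeta_m\sum_{z\in\Omega_{m-1}}\pi_{m-1}(z)\,\cD(\widehat F(z)).
\end{eqnarray}

The \emph{tagged} \textsc{ZRP} $(X,J)$ is the classical monotone coupling used in \cite{HS}. The background $X$ is a \textsc{ZRP}. Given its whole trajectory, $J$ is a time-inhomogeneous chain on $[n]$ with generator $a(X_s)L$, where $a(x):=(a_i(x_i))_{i\in[n]}$ acts by multiplication. We denote its transition matrices by $U_{s,t}$. Since $X+e_J$ is a \textsc{ZRP} with one more particle,
\begin{eqnarray}
\label{rep}
\widehat{S_tF}(x) & = & \EE_x\left[U_{0,t}\widehat F(X_t)\right].
\end{eqnarray}
This plays the role of the Helffer--Sj\"ostrand representation \cite{HeSj}. The next lemma holds for each background trajectory. Its first estimate is the adjoint form of the duality lemma of Pierre \& Schmitt \cite{PiSc}. Write $\|\chi\|_\star^2:=\|\chi\|^2+\tau\cD(\chi)$.

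\begin{lemma}[Energy decay]\label{lm:energy}
Let $U=U_{s,s+t}$, and let $\varphi,\chi\in\R^n$ satisfy $|\varphi|\le\chi$. Then
\begin{eqnarray*}
\cD(U\varphi)\ \le\ e^{-2\delta t/\tau}\cD(\varphi), & \quad & \|U\varphi\|\ \le\ C\|\chi\|_\star.
\end{eqnarray*}
If $t\ge\tau$, then moreover $\tau\cD(U\varphi)\le Ce^{-2\delta t/\tau}\|\chi\|_\star^2$.
\end{lemma}

\begin{proof}
For $0\le h\le t$, the vector $\varphi_h:=U_{s+t-h,s+t}\varphi$ solves $\dot\varphi_h=aL\varphi_h$, with a time-dependent $a\in[\delta,\Delta]^n$. Therefore,
\begin{eqnarray}
\label{decay}
\frac{d}{dh}\cD(\varphi_h)\ =\ -2\langle L\varphi_h,aL\varphi_h\rangle\ \le\ -2\delta\|L\varphi_h\|^2,
\end{eqnarray}
and the first claim follows from (\ref{gap}). Define $\chi_h$ in the same way. By (\ref{decay}) and Cauchy--Schwarz, the integral of $\|L\chi_h\|$ over $[k\tau,(k+1)\tau]\cap[0,t]$ is at most $e^{-\delta k}\sqrt{\tau\cD(\chi)/(2\delta)}$. Summing over $k$ gives $\|\chi_h\|\le C\|\chi\|_\star$. Since $|\varphi_h|\le\chi_h$, the second claim follows. Finally, $\cD(\varphi_h)\le\|\varphi_h\|\|L\varphi_h\|$, so (\ref{decay}) yields $\frac{d}{dh}\cD(\varphi_h)\le-\cD(\varphi_h)^2/(C\|\chi\|_\star^2)$. Hence $\tau\cD(\varphi_\tau)\le C\|\chi\|_\star^2$, and we apply the first claim from time $\tau$ onwards.
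\end{proof}

We record three consequences of (\ref{rep}). First, $\lip(S_tF)\le\lip(F)$. Second, applying Lemma \ref{lm:energy} to an eigenfunction shows that the spectral gap of $Q$ is at least $\delta/\tau$ (compare \cite{BCDP,HSgap}). Third, for $0\le F\le1$ we may take $\chi=1$ and use (\ref{gap}) to get $\lip(S_tF)\le C\ps^{-1/2}e^{-\delta t/\tau}$. Since $\dist\le m$, this gives
\begin{eqnarray}
\label{apriori}
\max_{x\in\Omega_m}d(x,t) & \le & Cm\,\ps^{-1/2}e^{-\delta t/\tau}.
\end{eqnarray}

We will also need to count the particles in crowded sites. For a large constant $C_0=C_0(\delta,\Delta)$, set $K_0:=C_0(1+\frac1{m\ps})\ell$ and $K:=4\Delta K_0/\delta$, so that $K\lesssim1$. Define
\begin{eqnarray*}
N_0(x)\ :=\ \sum_i(x_i-K_0mp_i)_+, & \quad & N(x)\ :=\ \sum_i(x_i-Kmp_i)_+.
\end{eqnarray*}
Then $N\le N_0$, and for every $\psi\in\R^n$,
\begin{eqnarray}
\label{split}
\sum_ix_i\psi_i^2 & \le & Km\|\psi\|^2+N(x)\|\psi\|_\infty^2.
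\end{eqnarray}

\begin{lemma}[Excess particles]\label{lm:excess}
We have $\pi(e^{N_0})\le e$, and hence $\mu(N_0)\le1+\ent(\mu)$ for every law $\mu$ on $\Omega_m$. Moreover, $\PP_x\left(N(X_t)>N_0(x)\right)\le m^{-2}$ for all $x\in\Omega_m$ and $t\ge0$.
\end{lemma}

\begin{proof}
For $A\subseteq[n]$, write $x(A):=\sum_{i\in A}x_i$. Iterating (\ref{palm}) and using $x_i\le r_i(x_i)/\delta$, the $k$-th factorial moment of $x(A)$ under $\pi$ is at most $(\Delta mp(A)/\delta)^k$. Thus $\pi(e^{x(A)})\le e^{2\Delta mp(A)/\delta}$. Since $K_0mp_i\ge C_0\ell$ and $\ell\ge\log n$,
\begin{eqnarray*}
\pi(e^{N_0})\ \le\ \sum_{A\subseteq[n]}\pi\left(e^{x(A)-K_0mp(A)}\right)\ \le\ \prod_i\left(1+e^{-(K_0-2\Delta/\delta)mp_i}\right)\ \le\ e.
\end{eqnarray*}
The bound on $\mu(N_0)$ is then the entropy inequality.

Now let $X'$ be a stationary \textsc{ZRP} whose coordinates are independent, with weights proportional to $(2\Delta K_0mp_i)^k/(r_i(1)\cdots r_i(k))$. The $i$-th coordinate lies stochastically between the Poisson laws with means $2K_0mp_i$ and $Kmp_i/2$. By Chernoff's bound, outside an event of probability $m^{-2}$, we have $X'_0\ge K_0mp$ and $X'_t\le Kmp$. As the rates are non-decreasing, the basic coupling makes $\sum_i(X_t(i)-X'_t(i))_+$ non-increasing in $t$. The last claim follows.
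\end{proof}

\subsection{Non-equilibrium Poincar\'e inequality}

The case $\tau<\Lambda$ will require a commutation relation. For $F\colon\Omega_{m+1}\to\R$, let
\begin{eqnarray*}
\Theta F(y) & := & \sum_ir_i(y_i)\Big(\sum_jP_{ij}\left(F(y+e_j-e_i)-F(y)\right)\Big)^2.
\end{eqnarray*}
Unlike in the carr\'e du champ, the average over destinations is taken before squaring.

\begin{lemma}[Commutation]\label{lm:commute}
For all $t\ge0$, we have $\Theta S_tF\le(1+\Delta t)S_t\Theta F$ pointwise.
\end{lemma}

\begin{proof}
Splitting $[0,t]$ at the jumps of $X$, write $U_{0,t}=e^{t_1a^1L}\cdots e^{t_ka^kL}$, and set $V_t:=e^{t_1La^1}\cdots e^{t_kLa^k}$. The matrix $V_t$ has non-negative entries and satisfies $LU_{0,t}=V_tL$. Its adjoint $V_t^*$ for $\langle\cdot,\cdot\rangle$ is the matrix $U_{0,t}$ of the time-reversed trajectory. Furthermore,
\begin{eqnarray*}
V_t1\ =\ 1+\int_0^tV_sL\,a(X_s)\,ds\ =\ 1+\int_0^tLU_{0,s}\,a(X_s)\,ds\ \le\ 1+\Delta t,
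\end{eqnarray*}
because $|L\psi|\le\osc(\psi)$. Put $g:=(L\widehat F)^2$. By (\ref{rep}) and Cauchy--Schwarz,
\begin{eqnarray*}
\big(L\widehat{S_tF}(x)\big)^2 & \le & (1+\Delta t)\,\EE_x\left[V_tg(X_t)\right].
\end{eqnarray*}
Fix $f\ge0$ on $\Omega_{m+1}$, and take $X$ stationary on $\Omega_m$. By (\ref{palm}), we have $\pi_{m+1}(f\,\Theta F)=\zeta_{m+1}\EE\langle\widehat f(X_0),g(X_0)\rangle$. Using this formula, time reversal and (\ref{rep}), we obtain
\begin{eqnarray*}
\frac{\pi_{m+1}(f\,\Theta S_tF)}{1+\Delta t} & \le & \zeta_{m+1}\EE\langle V_t^*\widehat f(X_0),g(X_t)\rangle\\
& = & \zeta_{m+1}\EE\langle U_{0,t}\widehat f(X_t),g(X_0)\rangle\ =\ \pi_{m+1}(S_tf\,\Theta F).
\end{eqnarray*}
The last expression equals $\pi_{m+1}(f\,S_t\Theta F)$, and $f\ge0$ was arbitrary.
\end{proof}

\begin{proposition}[Main estimate]\label{pr:poincare}
Let $F\colon\Omega_{m+1}\to\R$, $0\le t\lesssim\tau$ and $T\ge t+\tau$. Set $F_s:=S_{T-s}F$ and $u_s:=\widehat{F_s}$. Let $(X,J)$ be a tagged \textsc{ZRP} with $m$ background particles and any initial law. Then the martingale $M_s:=F_s(X_s+e_{J_s})$ satisfies $\EE[(M_t-M_0)^2]\lesssim W$, where
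\begin{eqnarray*}
W & := & \sup_{t\le s\le t+\tau}\EE\left[m\tau\,\cD(u_s(X_s))+N(X_s)\,\osc(u_s(X_s))^2\right].
\end{eqnarray*}
\end{proposition}

\begin{proof}
All quantities are evaluated at time $s$ and configuration $x=X_s$. We abbreviate $u=u_s(x)$, $r_i=r_i(x_i)$, $a_i=a_i(x_i)$ and $\sigma_i=\sigma_i(x_i)$. For an occupied site $i$, set
\begin{eqnarray*}
u^{ij} & := & u_s(x+e_j-e_i)-u_s(x)\ \in\ \R^n.
\end{eqnarray*}
Observation \ref{obs} says that the $i$-th coordinate of this vector is
\begin{eqnarray}
\label{relabel}
u^{ij}_i & = & u_j-u_i.
\end{eqnarray}
With sums restricted to occupied $i$, define
\begin{eqnarray*}
\mathsf A:=\sum_{i,j}r_iP_{ij}(u_j-u_i)^2,\qquad
\mathsf B:=\sum_{i,j}r_iP_{ij}\cD(u^{ij}),\qquad
\mathsf O:=\sum_{i,j}r_iP_{ij}\,\osc(u^{ij})^2.
\end{eqnarray*}

\emph{Step 1: second-order differences.} By (\ref{rep}), we have $(\partial_s+Q)u=-aLu$. Since $\cD$ is a quadratic form, it follows that $(\partial_s+Q)\cD(u)=\mathsf B+2\langle Lu,aLu\rangle$. Thus $s\mapsto\EE[\cD(u)]$ is non-decreasing, and
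\begin{eqnarray}
\label{second}
\EE\int_0^{t+\tau}\left(\mathsf B+2\delta\|Lu\|^2\right)ds\ \le\ \frac{W}{m\tau}, & \quad & \EE\int_0^{t+\tau}\mathsf O\,ds\ \lesssim\ W,
\end{eqnarray}
where the second bound uses $\mathsf O\le2\tau\mathsf B/\ps$. The predictable variation of $M$ has density
\begin{eqnarray*}
\sum_{i,j}r_iP_{ij}(u^{ij}_J)^2+a_J\sum_jP_{Jj}(u_j-u_J)^2 & \le & 2\mathsf A+2\mathsf O+\frac{\Delta}{\ps}\cD(u),
\end{eqnarray*}
by (\ref{relabel}). The expected integral of the last term is at most $\Delta tW/(\ps m\tau)\lesssim W$. It therefore suffices to show that $\EE\int_0^t\mathsf A\,ds\lesssim W$.

\emph{Step 2: following an ordinary particle.} Label the $m$ background particles, and let each one jump at rate $\sigma_i$ when at site $i$. Let $Z_s$ be the position of a particle whose label is uniform and independent of everything else. Then $\PP(Z_s=i\,|\,X_s)=X_s(i)/m$. Consider
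\begin{eqnarray*}
Y_s & := & u_{Z_s}-\langle u\rangle.
\end{eqnarray*}
When $Z_s=i$, its drift is
\begin{eqnarray*}
-a_i(Lu)_i+\langle aLu\rangle+\sigma_i\sum_jP_{ij}\left(u_j+u^{ij}_j-u_i-u^{ij}_i\right) & = & b^1+b^2+b^3,
\end{eqnarray*}
where
\begin{eqnarray*}
b^1:=\langle aLu\rangle,\qquad b^2:=\sigma_i\sum_jP_{ij}\left(u^{ij}_j-u^{ij}_i\right),\qquad b^3:=(\sigma_i-a_i)(Lu)_i.
\end{eqnarray*}
When $Z$ jumps from $i$ to $j$, the increment of $Y$ is $u_j-u_i+u^{ij}_j-\langle u^{ij}\rangle$, which is within $\osc(u^{ij})$ of $u_j-u_i$. Keeping only these jumps in the quadratic variation of the martingale $Y_s-\int_0^s(b^1+b^2+b^3)$, we find
\begin{eqnarray*}
\EE\int_0^t\mathsf A\,ds & \le & 2\,\EE\int_0^t\mathsf O\,ds+8m\,\EE[Y_t^2]+8\sum_{k=1}^3I_k,\qquad I_k:=m\,\EE\left[\Big(\int_0^tb^k\,ds\Big)^2\right].
\end{eqnarray*}
By (\ref{split}) and (\ref{gap}), we have $m\,\EE[Y_t^2]\le KW$. By (\ref{second}), $I_1\le mt\Delta^2\,\EE\int_0^t\|Lu\|^2ds\lesssim W$. It remains to bound $I_2$ and $I_3$.

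\emph{Step 3: the term $I_2$.} We use a form of the classical energy inequality for increasing processes. If $b$ and $\beta>0$ are bounded adapted processes with $\EE[\int_s^t\beta\,|\,\mathcal F_s]\le B$ for all $s\le t$, then
\begin{eqnarray}
\label{hardy}
\EE\left[\Big(\int_0^t|b|\,ds\Big)^2\right] & \le & 4B\,\EE\int_0^t\frac{|b|^2}{\beta}\,ds.
\end{eqnarray}
Indeed, with $\xi_s:=\int_0^s|b|$, Fubini's theorem gives $\EE\int_0^t\xi^2\beta\le B\,\EE[\xi_t^2]$. It then suffices to apply Cauchy--Schwarz to $\EE[\xi_t^2]=2\,\EE\int_0^t\xi|b|$.

Let $\phi_i:=G(i,i)$, and let $R(i,j):=\phi_i+\phi_j-2G(i,j)$ be the effective resistance. By (\ref{green}), $\cD(G(i,\cdot)-G(j,\cdot),\psi)=\psi_i-\psi_j$, so that $(\psi_i-\psi_j)^2\le R(i,j)\cD(\psi)$. When $Z_s=i$, set
\begin{eqnarray*}
\beta\ :=\ \sigma_i\sum_jP_{ij}R(i,j)\ =\ \sigma_i(L\phi)_i+2\sigma_i\left(\frac1{p_i}-1\right).
\end{eqnarray*}
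The first term on the right is the drift of $\phi_{Z_s}$. By (\ref{green}), we may thus take $B=(\tau+2\Delta t)/\ps\lesssim m\tau$. On the other hand, Cauchy--Schwarz gives $|b^2|^2\le\beta\,\sigma_i\sum_jP_{ij}\cD(u^{ij})$, whence $m\,\EE[|b^2|^2/\beta]\le\EE[\mathsf B]$. Combining (\ref{hardy}) with (\ref{second}) yields $I_2\lesssim W$.

\emph{Step 4: the term $I_3$.} By Cauchy--Schwarz,
\begin{eqnarray}
\label{I3}
I_3 & \le & t\,\EE\int_0^t\sum_ix_i(\sigma_i-a_i)^2(Lu)_i^2\,ds.
\end{eqnarray}
The integrand is at most $\Lambda\|Lu\|^2/\ps$. If $\Lambda\le\tau$, then $\Lambda\lesssim1$, and (\ref{second}) gives $I_3\lesssim W$.

Suppose instead that $\tau<\Lambda$, so that $\tau\lesssim1$ and $t\lesssim1$. The integrand in (\ref{I3}) is at most $\Delta^2\mathsf C/\delta$, where $\mathsf C:=\sum_ir_i(Lu)_i^2$. We compare $\mathsf C$ with
\begin{eqnarray*}
\Theta_s\ :=\ \Theta F_s(X_s+e_{J_s})\ =\ \sum_ir_i\Big(\sum_jP_{ij}u^{ij}_J\Big)^2+a_J(Lu)_J^2.
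\end{eqnarray*}
By (\ref{relabel}), $(Lu)_i=\sum_jP_{ij}u^{ij}_i$ for occupied $i$. Hence,
\begin{eqnarray*}
\mathsf C\ \le\ 2\Theta_s+2\mathsf O, & \quad & \Theta_s\ \le\ 2\mathsf C+2\mathsf O+\frac{\Delta}{\ps}\|Lu\|^2.
\end{eqnarray*}
Also, (\ref{split}) gives $\mathsf C\le\Delta Km\|Lu\|^2+\Delta N\,\osc(u)^2$. With (\ref{second}), this implies $\EE\int_t^{t+\tau}\Theta_{s'}\,ds'\lesssim W$. By Lemma \ref{lm:commute}, $\EE[\Theta_s]\le(1+\Delta s')\EE[\Theta_{s'}]$ for $s\le s'$. Averaging over $s'\in[t,t+\tau]$ gives $\EE[\Theta_s]\lesssim W$ for all $s\le t$. Thus $\EE\int_0^t\mathsf C\,ds\lesssim W$, and again $I_3\lesssim W$.
\end{proof}

\subsection{Fluctuations of the information content}

Fix an initial configuration $o\in\Omega_m$. In the spirit of \cite{STY}, we first perturb the Dirac mass at $o$ so that its log-density becomes Lipschitz. Let
\begin{eqnarray*}
\mu_0(x)\ \propto\ \pi(x)\,e^{-\omega\,\dist(o,x)}, & \quad & \omega\ :=\ \log\frac{\Delta m^3}{\delta\ps^3}\ \le\ C\ell.
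\end{eqnarray*}
Moving one particle multiplies $\pi$ by at most $\Delta m/(\delta\ps)$, and at most $n^{2k}$ configurations lie at distance $k$ from $o$. Hence $\mu_0(\dist(o,\cdot)=k)\le m^{-2k}$, so that
\begin{eqnarray}
\label{start}
\mu_0(o)\ \ge\ \frac12, & \quad & \mu_0\left(\dist(o,\cdot)^2\right)\ \le\ \frac{C}{m^2}.
\end{eqnarray}
In this section and the next, $X$ starts from $\mu_0$. We denote by $\mu_t$ its law at time $t$, by $f_t=S_tf_0$ its density, and we set $H(t):=\ent(\mu_t)$. By (\ref{rep}), the inequality $\max\widehat{f_0}\le e^\omega\min\widehat{f_0}$ is preserved in time, i.e. $\lip(\log f_t)\le\omega$. Since $\pi(\log f_t)\le0$,
\begin{eqnarray}
\label{crude}
H(t)\ \le\ (\mu_t-\pi)(\log f_t)\ \le\ m\omega\max_xd(x,t).
\end{eqnarray}

\begin{proposition}[Varentropy estimate]\label{pr:var}
Let $0\le t\lesssim\tau$, $w\ge2\tau$ and $k\ge0$. There is $T\in[t+w,t+w+\tau]$ such that $\Phi:=\EE[\log f_T(X_T)\,|\,X_t]$ satisfies
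\begin{eqnarray*}
\var(\Phi) & \lesssim & (1+H(t))\left(\frac1m+(1+k)e^{-2\delta w/\tau}\right)+\sup_{s\ge t}\EE\left[N(X_s){\bf 1}_{(N(X_s)>k)}\right].
\end{eqnarray*}
\end{proposition}

\begin{proof}
Since $-H'(s)=\cE(f_s,\log f_s)\ge4\cE(\sqrt{f_s},\sqrt{f_s})$, we can choose $T$ in the stated interval so that
\begin{eqnarray}
\label{fisher}
\tau\,\cE\big(\sqrt{f_T},\sqrt{f_T}\big) & \le & H(t).
\end{eqnarray}
Let $g:=\log f_T$. We lift $g$ to $\Omega_{m+1}$ by deleting a uniformly chosen particle:
\begin{eqnarray*}
F(y) & := & \frac1{m+1}\sum_jy_j\,g(y-e_j).
\end{eqnarray*}
For $z\in\Omega_{m-1}$, let $h_z:=\widehat{f_T}(z)/\langle\widehat{f_T}(z)\rangle$. Then, for $x\in\Omega_m$,
\begin{eqnarray}
\label{lift}
F(x+e_i)-g(x) & = & \frac1{m+1}\sum_jx_j\left(\log h_{x-e_j}(i)-\log h_{x-e_j}(j)\right).
\end{eqnarray}
In particular, $\lip(F)\le\omega$. Each $h=h_z$ satisfies $|\log h|\le\omega$. The elementary inequality $v\le(1+v)(1-e^{-v})$, valid for $v\ge0$, then gives
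\begin{eqnarray}
\label{log}
\max\{1,\sqrt h\}\,|\log h| & \le & (2+\omega)\,|\sqrt h-1|.
\end{eqnarray}
Moreover, $\langle h\rangle=1$ implies
\begin{eqnarray}
\label{hell}
\|\sqrt h-1\|^2\ =\ 2\big(1-\langle\sqrt h\rangle\big)\ \le\ 2\big(1-\langle\sqrt h\rangle^2\big)\ \le\ 2\tau\cD(\sqrt h).
\end{eqnarray}
By (\ref{lift}) and (\ref{log}), we have $|\widehat F(x)-g(x)|\le\chi(x)$, where $\chi(x)\in\R^n$ is defined by
\begin{eqnarray*}
\chi(x) & := & \sum_j\frac{x_j}{m}\left((2+\omega)\left|\sqrt{h_{x-e_j}}-1\right|+\left|\log h_{x-e_j}(j)\right|\right).
\end{eqnarray*}
We use the convexity of $\|\cdot\|_\star^2$, the bounds $\cD(|\psi|)\le\cD(\psi)$ and $x_j\le r_j(x_j)/\delta$, and the identity (\ref{palm}) with $z=x-e_j$. This yields
\begin{eqnarray*}
\EE\|\chi(X_T)\|_\star^2 & \le & \frac{2\zeta_m}{\delta m}\sum_z\pi_{m-1}(z)\langle\widehat{f_T}(z)\rangle\left((2+\omega)^2\|\sqrt{h_z}-1\|_\star^2+\langle h_z\log^2h_z\rangle\right)\\
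& \lesssim & \frac{\tau}{m}\,\cE\big(\sqrt{f_T},\sqrt{f_T}\big)\ \le\ \frac{H(t)}{m},
\end{eqnarray*}
where the second line follows from (\ref{log}), (\ref{hell}), (\ref{dirichlet}) and (\ref{fisher}).

Now add a tagged particle at any site, and let $u_s$ and $M_s$ be as in Proposition \ref{pr:poincare}. Set $\Phi_s:=S_{T-s}g(X_s)$, so that $\Phi=\Phi_t$. By (\ref{rep}),
\begin{eqnarray*}
D_s\ :=\ u_s(X_s)-\Phi_s\ =\ \EE\left[\left.U_{s,T}\big(\widehat F(X_T)-g(X_T)\big)\right|X_s\right].
\end{eqnarray*}
For $s\le t+\tau$ we have $T-s\ge w-\tau\ge\tau$. Lemma \ref{lm:energy} and Jensen's inequality therefore give
\begin{eqnarray}
\label{small}
\EE\|D_s\|^2\ \lesssim\ \frac{H(t)}{m}, & \quad & m\tau\,\EE\left[\cD(u_s(X_s))\right]\ \lesssim\ e^{-2\delta w/\tau}H(t).
\end{eqnarray}
By (\ref{gap}) and $\osc(u_s)\le\omega$,
\begin{eqnarray*}
N\,\osc(u_s)^2 & \le & \frac{2k\tau}{\ps}\cD(u_s)+\omega^2N{\bf 1}_{(N>k)}.
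\end{eqnarray*}
Thus Proposition \ref{pr:poincare} shows that $\EE[(M_t-M_0)^2]$ obeys the claimed bound. So does $\EE[(M_s-\Phi_s)^2]$ for $s\in\{0,t\}$, by (\ref{small}) and (\ref{gap}), because $|M_s-\Phi_s|\le\|D_s\|+\osc(D_s)$. Finally, $\lip(S_Tg)\le\omega$ and (\ref{start}) give $\var(\Phi_0)\lesssim m^{-2}$. Since $\var(\Phi)=\var(\Phi_0)+\EE[(\Phi_t-\Phi_0)^2]$, the proof is complete.
\end{proof}

\subsection{The bootstrap argument}

We now prove Theorem \ref{th:window} for the initial configuration $o$. Let $t_0:=\tmix(o,1-\varepsilon)$. By (\ref{apriori}), $t_0\le C\tau\ell$. All times $t$ at which we apply Proposition \ref{pr:var} will lie in $[t_0,C\kappa\tau]$.

We first adapt the reversed Pinsker inequality of \cite{Salez}. Let $t\ge t_0$, and take $T,\Phi$ from Proposition \ref{pr:var}. The set $A:=\{S_{T-t}f_T\le2/\varepsilon\}$ satisfies $\pi(A)\ge1-\varepsilon/2$. Hence $S_t(o,A)\ge\varepsilon/2$, and $\mu_t(A)\ge\varepsilon/4$ by (\ref{start}). On $\{X_t\in A\}$, Jensen's inequality gives $\Phi\le\log(2/\varepsilon)$. Since $\EE[\Phi]=H(T)$, Chebyshev's inequality implies
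\begin{eqnarray}
\label{pinsker}
H(T) & \le & \log\frac2\varepsilon+2\sqrt{\frac{\var(\Phi)}{\varepsilon}}.
\end{eqnarray}

\emph{Step 1: reducing the entropy to a power of $\kappa$.} Take $k=0$ and $w=2\tau$. By Lemma \ref{lm:excess}, $\EE[N(X_s)]\le1+H(t)$ for $s\ge t$, so Proposition \ref{pr:var} gives
\begin{eqnarray}
\label{rough}
\var(\Phi) & \lesssim & 1+H(t).
\end{eqnarray}
By (\ref{pinsker}), there is $1\le B\lesssim1$ such that $1+H(t+3\tau)\le B\sqrt{1+H(t)}$. In other words, the positive part of $\log((1+H)/B^2)$ is at least halved every $3\tau$ units of time. By (\ref{crude}), it is at most $C\kappa$ at time $t_0$. Hence $H(t_1)\lesssim1$ for some $t_1\in[t_0,t_0+C\tau\log\kappa]$.

\emph{Step 2: uniform integrability of the excess.} Apply Proposition \ref{pr:var} at $t=t_1$, again with $k=0$ and $w=2\tau$, and call the resulting time $t_2$. By (\ref{rough}), $\EE[\Phi^2]\lesssim1$. The variable $\xi:=(N_0-\log f_{t_2})(X_{t_2})$ satisfies $\EE[e^\xi]=\pi(e^{N_0})\le e$, so $\EE[\xi_+^2]\le C$. Since
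\begin{eqnarray*}
0\ \le\ \Psi\ :=\ \EE\left[N_0(X_{t_2})\,|\,X_{t_1}\right]\ \le\ \Phi+\EE\left[\xi_+\,|\,X_{t_1}\right],
\end{eqnarray*}
we get $\EE[\Psi^2]\lesssim1$. Fix $s\ge t_2$. By Lemma \ref{lm:excess} and the Markov property, we have $N(X_s)\le\min\{N_0(X_{t_1}),N_0(X_{t_2})\}$ outside an event of probability $2m^{-2}$. As $N\le m$, it follows that for $k>0$,
\begin{eqnarray}
\label{ui}
\EE\left[N(X_s){\bf 1}_{(N(X_s)>k)}\right]\ \le\ \frac2m+\EE\left[\Psi\,{\bf 1}_{(N_0(X_{t_1})>k)}\right]\ \lesssim\ \frac1m+\frac1{\sqrt k}.
\end{eqnarray}
The last step uses Cauchy--Schwarz and $\EE[N_0(X_{t_1})]\le1+H(t_1)\lesssim1$.

\emph{Step 3: reducing the entropy to a constant.} Apply Proposition \ref{pr:var} at $t=t_2$, with $k=e^{\delta w/\tau}$. By (\ref{ui}), there is $B'\lesssim1$ such that for all $w\ge2\tau$,
\begin{eqnarray*}
\var(\Phi) & \le & B'\left(\frac1m+e^{-\delta w/(2\tau)}\right).
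\end{eqnarray*}
If $m\ge2B'$, we can make this at most $1$ with $w\le C\tau\log\kappa$, and (\ref{pinsker}) gives $H(T)\le C$. If $m<2B'$, then $\ell\le C\log\kappa$, and (\ref{crude}) and (\ref{apriori}) directly give $H(C\tau\log\kappa)\le1$. In both cases, $H(t_3)\le C$ for some $t_3\le t_0+C\tau\log\kappa$. By (\ref{start}), the density $f$ of $S_{t_3}(o,\cdot)$ is at most $2f_{t_3}$. Hence $H(o,t_3)\le2H(t_3)+C$, which proves (\ref{collapse}).

To finish, we truncate as in \cite{Salez}. For $b>0$, we have $\pi(f{\bf 1}_{(f>e^b)})\le(1+H(o,t_3))/b$, while $f{\bf 1}_{(f\le e^b)}$ has norm at most $e^{b/2}$ in $L^2(\pi)$. As the spectral gap is at least $\delta/\tau$,
\begin{eqnarray*}
d(o,t_3+s) & \le & \frac{1+H(o,t_3)}{b}+e^{b/2-\delta s/\tau}.
\end{eqnarray*}
This is at most $\varepsilon$ for suitable $b\le C$ and $s\le C\tau$, and (\ref{window}) follows. \qed

\subsection{Lower bound on the mixing time}

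It remains to show that the window is negligible compared to the mixing time. Fix $\varphi\in\R^n$ with $L\varphi=-\varphi/\tau$ and $\|\varphi\|=1$, its sign being chosen so that $\gamma:=\max\varphi=\|\varphi\|_\infty$. The observable $\sum_ix_i\varphi_i$ is not an eigenfunction of $Q$, so we estimate its mean by linear response. The error will be controlled by the following estimate, proved by the perturbation method of Meyers \cite{Meyers}.

\begin{lemma}[Higher integrability]\label{lm:meyers}
There is $q=q(\delta,\Delta)\in(2,4)$ such that, for every $t\ge0$ and every background trajectory, the vectors $v_s:=U_{s,t}\varphi$ satisfy
\begin{eqnarray*}
\frac1\tau\int_0^t\left\langle|\tau Lv_s|^q\right\rangle ds & \le & C\gamma^q.
\end{eqnarray*}
\end{lemma}

\begin{proof}
Consider the operator $\mathcal Tg(s):=\int_0^s\Delta Le^{(s-s')\Delta L}g(s')\,ds'$ on functions on $[0,t]\times[n]$, with the measure $ds\otimes p$. Diagonalizing $L$ shows that its $L^2$ norm is at most $1$. Lamberton's maximal regularity theorem \cite{Lamberton} states that, for any symmetric Markov semi-group on a $\sigma$-finite measure space, the corresponding operator is bounded on $L^q$ for each $1<q<\infty$. The bound depends only on $q$, since a countable disjoint union of time-rescaled reversible chains again defines such a semi-group. Interpolating between $L^2$ and $L^4$, we may choose $q>2$ so that $(1-\delta/\Delta)\|\mathcal T\|_{q\to q}\le1-\delta/(2\Delta)$.

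Now $s\mapsto v_{t-s}$ solves $\dot v=\Delta Lv-(\Delta-a)Lv$. By Duhamel's formula, $g(s):=\tau Lv_{t-s}$ satisfies
\begin{eqnarray*}
g(s) & = & -e^{-\Delta s/\tau}\varphi-\mathcal T\left[(1-a/\Delta)g\right](s).
\end{eqnarray*}
Taking $L^q$ norms and absorbing the last term gives the claim.
\end{proof}

\begin{proposition}[Slow decay of entropy]\label{pr:lower}
In the setting of Theorem \ref{th:cutoff}, there is $c=c(\delta,\Delta)>0$ such that $\max_xH(x,c\tau\log m)\to\infty$.
\end{proposition}

\begin{proof}
Set $\theta:=1-2/q\in(0,\frac12)$, $c:=\theta/(100\Delta)$, $t:=c\tau\log m$ and
\begin{eqnarray*}
\eta\ :=\ e^{-\Delta t/\tau}\ =\ m^{-\theta/100}.
\end{eqnarray*}
Passing to subsequences, we may treat the following two cases separately.

\emph{Case 1: $\gamma\ge\eta^{-2}$.} Let $A:=\{\varphi>\eta\gamma/2\}$, so that $p(A)\le4\eta^2$. Consider a walk $Z$ with generator $L$, started at a maximizer of $\varphi$. Stop the martingale $e^{s/\tau}\varphi_{Z_s}$ upon exit from $A$ or at time $\Delta t$. This shows that $Z$ stays in $A$ until time $\Delta t$ with probability at least $\eta/2$. Now start all $m$ particles at that maximizer. They can be realized as independent copies of $Z$, run at random speeds at most $\Delta$. Hence $X_t(A)$ dominates a binomial variable with parameters $(m,\eta/2)$, and $m\eta\to\infty$. By (\ref{palm}), its equilibrium mean is at most $\Delta mp(A)/\delta=o(m\eta)$. Thus the total-variation distance tends to $1$, and the entropy diverges.

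\emph{Case 2: $\gamma<\eta^{-2}$.} Let $k:=\lfloor m^{2/3}\rfloor$, and let $X^0=X$ be a stationary \textsc{ZRP} with $m-k$ particles. For $l=1,\ldots,k$, let $J^l$ be a tagged particle over the background $X^{l-1}$, and set $X^l:=X^{l-1}+e_{J^l}$. Then $X^k$ is a \textsc{ZRP} with $m$ particles. The initial positions $J^l_0$ are i.i.d., independent of $X$, with density $\psi_0:=1+b\varphi/\gamma$ with respect to $p$. We will compare the choices $b=0$ and $b=1$.

Fix $l$, and let $\psi_s$ be the density of $J^l_s$ given the trajectories of $X,J^1,\ldots,J^{l-1}$. It solves $\dot\psi_s=L(a(X^{l-1}_s)\psi_s)$. Let $v_s:=U_{s,t}\varphi$ be computed in the background $X$, and set $\alpha_s:=|a(X^{l-1}_s)-a(X_s)|$. Write $\|\cdot\|_q$ for the $L^q$ norm under $\PP\otimes\frac{ds}{\tau}\otimes p$, with $s\in[0,t]$. Differentiating $\langle\psi_s,v_s\rangle$ and using H\"older's inequality, we get
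\begin{eqnarray}
\label{response}
\left|\EE[\varphi_{J^l_t}]-\EE\langle\psi_0,v_0\rangle\right|\ \le\ \EE\int_0^t\langle\alpha_s\psi_s,|Lv_s|\rangle\,ds\ \le\ \|\alpha\psi\|_1^{\theta}\,\|\alpha\psi\|_2^{1-\theta}\,\|\tau Lv\|_q.
\end{eqnarray}
The last factor is at most $C\gamma$, by Lemma \ref{lm:meyers}. For the middle one, note that
\begin{eqnarray*}
\frac{d}{ds}\left\langle\psi_s-1,(-L)^{-1}(\psi_s-1)\right\rangle\ =\ -2\left\langle a(X^{l-1}_s)\psi_s,\psi_s-1\right\rangle\ \le\ 2\Delta-2\delta\|\psi_s\|^2.
\end{eqnarray*}
The differentiated quantity is non-negative and initially at most $\tau$, so $\|\alpha\psi\|_2^2\le C\log m$.

We turn to $\|\alpha\psi\|_1=\frac1\tau\EE\int_0^t\alpha_s(J^l_s)\,ds$. Call a site \emph{light} if $p_i\le m^{-3/4}$, and \emph{heavy} otherwise. We have $\alpha_s(J^l_s)=0$ unless $J^l_s=J^{l'}_s$ for some $l'<l$. Dynkin's formula for $G(J^l_s,J^{l'}_s)$, whose initial mean is at most $\tau$, together with (\ref{green}), gives
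\begin{eqnarray*}
2\delta\,\EE\int_0^t\sum_i\frac{1}{p_i}{\bf 1}_{(J^l_s=J^{l'}_s=i)}\,ds & \le & 2\Delta t+\tau\left(2+\log\frac1\ps\right).
\end{eqnarray*}
Light sites thus contribute at most $Ckm^{-3/4}\ell\le m^{-1/12+o(1)}$.

Under hypothesis (b) there are no heavy sites, so assume (a). By (\ref{palm}), for $j\ge0$,
\begin{eqnarray*}
(1-p_i)\,r_i(j+1)\,\PP(X_s(i)=j+1) & = & p_i\,\EE\Big[{\bf 1}_{(X_s(i)=j)}\sum_{i'\ne i}r_{i'}(X_s(i'))\Big]\\
& \ge & \delta p_i(m-k-j)\,\PP(X_s(i)=j).
\end{eqnarray*}
Let $c':=\delta/(16\Delta)$. At a heavy site and for large $m$, these probabilities at least double at each step as long as $j+1\le2c'm^{1/4}$. So, for each $s$, with probability $1-o(1/m)$ every heavy site holds at least $c'm^{1/4}$ particles of $X_s$. On the other hand,
\begin{eqnarray*}
|\sigma_i(j+1)-\sigma_i(j)|\ =\ \frac{|a_i(j)-\sigma_i(j)|}{j+1}\ \le\ \frac{\sqrt\Lambda}{j^{3/2}},
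\end{eqnarray*}
which implies $|a_i(j')-a_i(j)|\le5\sqrt{\Lambda/j}$ for $1\le j\le j'\le m$. Heavy sites thus contribute at most $m^{-1/8+o(1)}$. Altogether, the right-hand side of (\ref{response}) is at most $\gamma\,m^{-\theta/12+o(1)}=o(\eta^3)$, uniformly in $l$.

We next evaluate the main term. The generator of the tagged \textsc{ZRP} acts on functions $u\colon\Omega_{m-k}\to\R^n$ by $\widehat Qu:=Qu+aLu$. Consider the semi-definite form $[u,u']:=\EE\,\cD(u(X_0),u'(X_0))$. Its kernel is stable under $\widehat Q$, and
\begin{eqnarray*}
[u,\widehat Qu'] & = & [u,Qu']-\EE\langle Lu(X_0),a(X_0)Lu'(X_0)\rangle
\end{eqnarray*}
is symmetric in $(u,u')$. Viewing $\varphi$ as a constant function, we have $[\varphi,\varphi]=1/\tau$ and $[\varphi,\widehat Q\varphi]\ge-\Delta/\tau^2$. The spectral theorem and Jensen's inequality then give
\begin{eqnarray*}
\EE\langle\varphi,v_0\rangle\ =\ \tau\,[\varphi,e^{t\widehat Q}\varphi]\ \ge\ e^{-\Delta t/\tau}\ =\ \eta.
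\end{eqnarray*}
Let $\Sigma(x):=\sum_ix_i\varphi_i$. Summing (\ref{response}) over $l$, we see that the values of $\EE[\Sigma(X^k_t)]$ for $b=1$ and $b=0$ differ by at least $k(\eta/\gamma-o(\eta^3))\ge(1-o(1))k\eta^3$.

Finally, $\pi$ is also the reversible law of the mean-field \textsc{ZRP}, whose total jump rate is at most $\Delta m$, and $\lip(\Sigma)\le2\gamma$. Theorem \ref{th:HS} and Herbst's argument give $\log\pi(e^{\lambda(\Sigma-\pi(\Sigma))})\le Cm\gamma^2\lambda^2$ for all $\lambda\in\R$. By the entropy inequality, every law $\mu$ on $\Omega_m$ satisfies
\begin{eqnarray*}
|\mu(\Sigma)-\pi(\Sigma)| & \le & C\gamma\sqrt{m\,\ent(\mu)}.
\end{eqnarray*}
For one of the two values of $b$, the law of $X^k_t$ therefore has entropy at least $k^2\eta^{10}/(Cm)$, which diverges. By convexity, so does $\max_xH(x,t)$.
\end{proof}

We can now prove Theorem \ref{th:cutoff}. Under either hypothesis, $\log\kappa=o(\log m)$. Fix $\varepsilon\in(0,\frac12)$. By (\ref{collapse}), the entropy from every initial configuration is bounded at time $\tmix(1-\varepsilon)+C\tau\log\kappa$. By Proposition \ref{pr:lower}, this time eventually exceeds $c\tau\log m$. Together with (\ref{apriori}), we obtain
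\begin{eqnarray*}
(c-o(1))\,\tau\log m\ \le\ \tmix(1-\varepsilon)\ \le\ \tmix(\varepsilon)\ \le\ \left(\frac{3}{2\delta}+o(1)\right)\tau\log m.
\end{eqnarray*}
Maximizing over $x$ in (\ref{window}) gives $\tmix(\varepsilon)-\tmix(1-\varepsilon)=o(\tau\log m)$, and (\ref{cutoff}) follows. \qed

\end{document}
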